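\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\bT}{\mathbf T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fc}{\mathfrak c}
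\newcommand{\fn}{\mathfrak n}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\la}{\mathrm{la}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Red}{Red}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator*{\ord}{ord}

\begin{document}

\title[Anticyclotomic twists in towers of higher rank]{On the non-vanishing of anticyclotomic twists in towers of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a CM extension of a totally real field $F$, and let $\pi$ be a non-CM Hilbert cusp form over $F$ of parallel weight two with trivial central character. Fix primes of $F$ above $p$, of any degree, which do not split in $K$, and a prime $\fl\nmid p$ of degree one. We prove that $L(s,\pi\times\chi)$ vanishes to order at most one at the centre for \emph{every} ring class character $\chi$ ramified at these primes, as soon as the exponent of $\fl$ in its conductor exceeds a bound which is independent of the ramification above $p$. No assumption is made on $\pi$ at $p$. As an application we obtain stability results for Mordell--Weil groups in ring class towers. The main local result is that an admissible unitary Banach representation of an inner form of $\PGL_2$ with an infinitesimal character remains admissible on any elliptic torus.
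\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $F$ be a totally real field and $K$ a totally imaginary quadratic extension of $F$, with quadratic character $\eta$. Let $\pi$ be a cuspidal automorphic representation of $\PGL_2(\A_F)$ of parallel weight two. By a \emph{ring class character} we mean a finite order character $\chi$ of $\A_K^\times/K^\times\A_F^\times$. The Rankin--Selberg $L$-function $L(s,\pi\times\chi)$ is then self-dual, with a sign $\epsilon(\pi,\chi)=\pm1$. A conjecture going back to Mazur \cite{Maz} predicts that, when the conductor of $\chi$ is supported on a fixed finite set of primes, the order of vanishing at $s=1/2$ is generically the smallest one that the sign allows.

For $F=\Q$ and one prime this was proved by Vatsal \cite{Vat02}, \cite{Vat03} and Cornut \cite{Cor}. Over a general $F$, Cornut and Vatsal \cite{CV07} showed under mild hypotheses that for any prime $\fp$ and all large $n$ there \emph{exists} a character of conductor $\fp^n$, with prescribed tame part, for which the order of vanishing is minimal; see \cite{AN} for several primes. If $F_\fp=\Q_p$, Galois conjugation turns this into a statement about all characters. If $d=[F_\fp:\Q_p]>1$ it does not: the tower has $\Z_p$-rank $d$, and a Galois orbit contains about $p^n$ of the roughly $p^{dn}$ characters of order $p^n$. When $\pi$ is ordinary at $\fp$, different orbits are linked by a bounded $p$-adic $L$-function (see for example \cite{Hung}). This link is missing when $\pi$ is not ordinary, and in particular when $\pi_\fp$ is supercuspidal.

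In this paper we prove the predicted non-vanishing for all characters of such a tower at once, provided that they are sufficiently ramified at one further prime. We fix the following data:
\begin{itemize}
\item a prime number $p$, and a set $\Sigma$ of primes of $F$ above $p$ which are inert or ramified in $K$;
\item a prime $\fl$ of $F$ with $F_\fl=\Q_\ell$, where $\ell\neq p$;
\item a nonzero ideal $\fc$ of $\cO_F$, prime to $\fl$ and to $\Sigma$.
\end{itemize}

\begin{theorem}\label{thm:main}
Assume that $\pi$ does not have complex multiplication. There is an integer $k_0$ with the following property. If $\chi$ is a ring class character of conductor
\[
\fc'\,\fl^{k}\prod_{\fp\in\Sigma}\fp^{n_\fp},\qquad \fc'\mid\fc,\quad k\geq k_0,\quad n_\fp\geq0\ \text{arbitrary},
\]
then
\[
\ord_{s=1/2}L(s,\pi\times\chi)=\begin{cases}0&\text{if }\epsilon(\pi,\chi)=+1,\\ 1&\text{if }\epsilon(\pi,\chi)=-1.\end{cases}
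\]
\end{theorem}

The content of the theorem is that $k_0$ does not depend on the $n_\fp$. There is no condition on the fields $F_\fp$, on the local components of $\pi$ or on its residual Galois representation, and $p=2$ is allowed. To our knowledge, for a non-ordinary prime $\fp$ of degree greater than one, minimal vanishing was not previously known for any set of characters which is stable under twisting by all characters of $\fp$-power conductor. The theorem is not the whole of Mazur's conjecture: it says nothing about the characters with $k<k_0$, nor about primes $\fp$ which split in $K$. The bound $k_0$ is not effective.

Combined with theorems of Nekov\'a\v{r}, Theorem \ref{thm:main} has the following consequence. Let $H_k$ be the union over $n$ of the ring class fields of conductor $\fl^k\prod_{\fp\in\Sigma}\fp^n$, and let $H_\infty=\bigcup_kH_k$.

\begin{theorem}\label{thm:MW}
Let $A$ be a modular elliptic curve over $F$ without complex multiplication, whose conductor $\fn$ is prime to $\fl$, to $\Sigma$ and to the discriminant of $K/F$. Put $\epsilon=(-1)^{[F:\Q]}\eta(\fn)$. The following hold for all large $k$.

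(i) If $\epsilon=+1$, then $A(H_\infty)=A(H_k)$.

(ii) If $\epsilon=-1$, then $(A(H_\infty)/A(H_k))\otimes\C$ is the direct sum, with multiplicity one, of all characters of $\Gal(H_\infty/K)$ which do not factor through $\Gal(H_k/K)$.
\end{theorem}

The uniformity in Theorem \ref{thm:main} comes from a finiteness theorem for $p$-adic representations. For $\fp\in\Sigma$ let $D_\fp$ be a quaternion algebra, possibly split, over a finite extension $L_\fp$ of $\Q_p$, and let $L'_\fp\subset D_\fp$ be a quadratic field extension of $L_\fp$. Put
\[
G=\prod_{\fp\in\Sigma}D_\fp^\times/L_\fp^\times,\qquad T=\prod_{\fp\in\Sigma}L_\fp'^\times/L_\fp^\times .
\]

\begin{theorem}\label{thm:torus}
Let $\Pi$ be an admissible unitary $p$-adic Banach representation of $G$ whose locally analytic vectors have an infinitesimal character. Then the restriction of $\Pi$ to $T$ is admissible.
\end{theorem}

Theorem \ref{thm:torus} refines the bound $\dim T$ for the Gelfand--Kirillov dimension of $\Pi$. We prove it by finding elements which act nilpotently on a graded module attached to the reduction of $\Pi$. This way of bounding a representation was introduced in \cite{BHHMS} for $\GL_2$ and carried over to quaternion algebras in \cite{HW}. Sorgdrager \cite{Sor} showed how to obtain such elements from the symbols of the Casimir operators at varying radii of analyticity. From Sorgdrager's ideal, Zhao \cite{Zhao} deduced Theorem \ref{thm:torus} when $p>2$, $G$ has one factor and $T$ is a ramified torus. For an unramified torus and residue degree greater than one, the leading terms of the Casimir operators do not suffice. Our additional ingredient is a concavity argument which compares two different radii (\S\ref{ss:proof-torus}); it treats all elliptic tori and all $p$ in the same way.

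Theorem \ref{thm:main} is deduced as follows. By the formulas of Waldspurger and of Yuan--Zhang--Zhang, it is enough to find a vector $f_\chi$ on which a toric period, or a Heegner point, is nonzero. We take $f_\chi$ to be a $\chi$-eigenvector for $T$. Its level grows with the $n_\fp$, but after normalization its reduction modulo $p$ is fixed by a pro-$p$ open subgroup of $T$ which does not depend on $\chi$. By Theorem \ref{thm:torus} only finitely many reductions occur. Each of them is handled by the equidistribution theorem of \cite{CV05} at $\fl$, together with the trace argument over finite fields used by Vatsal \cite{Vat03} (following Washington and Sinnott) and, for the derivative, Cornut's method \cite{Cor} of reducing at an inert prime.

The paper is organized as follows. In \S\ref{sec:torus} we prove Theorem \ref{thm:torus}. In \S\ref{sec:forms} we construct the norm with which the vectors $f_\chi$ are normalized, and we prove that they have finitely many reductions. Theorems \ref{thm:main} and \ref{thm:MW} are proved in \S\ref{sec:nonvanishing}.

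\subsection{Notation}

We fix embeddings of $\overline\Q$ into $\C$ and into $\overline\Q_p$. The valuation $v$ on $\overline\Q_p$ is normalized by $v(p)=1$, and $\log_p$ denotes the \emph{real} logarithm to the base $p$. The coefficient field $E\subset\overline\Q_p$ is finite over $\Q_p$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$. Banach norms over $E$ take values in $|E|$. We write $D(G_0,E)$ for the algebra of locally $\Q_p$-analytic distributions on a compact $p$-adic Lie group $G_0$.

We write $\A_f$ for the finite ad\`eles of $F$, and $\bT$ for the torus over $F$ with $\bT(F)=K^\times/F^\times$. Ring class characters are the continuous characters of the profinite group $\bT(F)\backslash\bT(\A_f)$, and ring class fields are the corresponding abelian extensions of $K$. The maximal compact subgroup of $\bT(F_w)$ is denoted by $T_w^c$; it is all of $\bT(F_w)$ if $w$ does not split in $K$.

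\section{Restriction to an elliptic torus}\label{sec:torus}

Let $G$, $T$ and $\Pi$ be as in Theorem \ref{thm:torus}. We may assume that $E$ contains all conjugates of the fields $L'_\fp$. Let $\Pi^\circ$ be the unit ball of $\Pi$ and $M=\Hom_\cO(\Pi^\circ,\cO)$. We have to show that $M$ is finitely generated over $\cO[\![T_0]\!]$ for some open subgroup $T_0$ of $T$.

\subsection{The Iwasawa algebra}

Let $\fg$ and $\ft$ be the Lie algebras of $G$ and $T$ over $\Q_p$. Fix $\fp\in\Sigma$ and drop it from the notation. Write $D=L'\oplus L'j$, where conjugation by $j$ induces the nontrivial automorphism of $L'/L$. The factor of $\fg$ at $\fp$ is the direct sum of $L'j$ and of the factor of $\ft$ at $\fp$.

Let $e$ and $f$ be the ramification index and the residue degree of $L'/\Q_p$. Let $\varpi'$ be a uniformizer of $L'$, and let $\theta_1,\dots,\theta_f\in\cO_{L'}$ lift a basis of the residue field. Let $(a_{kl})$ be the basis of $L'$ which is dual, for the trace form, to the basis $(\varpi'^k\theta_l)$, where $0\le k<e$ and $1\le l\le f$. Put $X_{kl}=a_{kl}j\in\fg$. For an embedding $\tau:L'\to E$, the element
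\[
x_\tau=\sum_{k,l}\tau(\varpi'^k\theta_l)X_{kl}\in\fg\otimes_{\Q_p}E
\]
spans the $\tau$-eigenspace of $L'j\otimes_{\Q_p}E$ for left multiplication by $L'$.

Fix one $\tau$, and let $\tau'\neq\tau$ be the embedding with the same restriction to $L$. Then $x_\tau$ and $x_{\tau'}$ are opposite root vectors in one of the factors $\mathfrak{sl}_2$ of $\fg\otimes E$. The Casimir element of this factor acts by a scalar on the dual $(\Pi^{\la})'$. Hence, as operators on this space,
\begin{equation}\label{eq:casimir}
x_\tau x_{\tau'}=c_2h^2+c_1h+c_0
\end{equation}
for some $h\in\ft\otimes E$ and $c_i\in E$. We fix a $\Q_p$-basis of $\ft$ and scale $h$ so that its coordinates lie in $\cO$.

This basis of $\ft$, together with the $X_{kl}$ for all $\fp$, is a basis $X_1,\dots,X_d$ of $\fg$. We attach a real \emph{weight} $\omega_i$ to each $X_i$. The weight of $X_{kl}$ is
\[
\omega(k):=2p^{1-k/e},
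\]
and the basis vectors of $\ft$ have weight $W$, where $W\geq2p$ is chosen so that
\begin{equation}\label{eq:W}
2\log_p(W/2p)+v(c_2)>f\qquad\text{for every }\fp\in\Sigma.
\end{equation}

For a large integer $\nu$, let $G_0=\exp(\bigoplus_i\Z_pp^\nu X_i)$ and $T_0=G_0\cap T$, and put
\[
\omega\Bigl(\exp\sum_iz_ip^\nu X_i\Bigr)=\min_i\bigl(v(z_i)+\omega_i\bigr).
\]
The structure constants of the basis $(p^\nu X_i)$ tend to $0$ as $\nu\to\infty$. So for large $\nu$ the Campbell--Hausdorff formula shows that $\omega$ is a $p$-valuation on $G_0$, with ordered basis $g_i=\exp(p^\nu X_i)$, and that $\omega(ghg^{-1}h^{-1})\geq\omega(g)+\omega(h)+1$. We fix such a $\nu$.

Let $\Lambda=\cO[\![G_0]\!]$ and $b_i=g_i-1$. Each element of $\Lambda$ is uniquely a series in the ordered monomials $b^\alpha$. Put $|\alpha|=\sum_i\alpha_i\omega_i$ and, for $0<s\le1$,
\[
w_s\Bigl(\sum_\alpha c_\alpha b^\alpha\Bigr)=\min_\alpha\bigl(v(c_\alpha)+s|\alpha|\bigr).
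\]
By Lazard's theorem \cite[\S28]{Sch}, $w_1$ is a valuation with $w_1(g-1)\geq\omega(g)$. Thus $w_1(b_ib_j-b_jb_i)\geq\omega_i+\omega_j+1$, and reordering gives
\begin{equation}\label{eq:structure}
b^\beta b^\gamma=b^{\beta+\gamma}+\sum_\alpha c_\alpha b^\alpha,\qquad v(c_\alpha)\geq0,\quad v(c_\alpha)+|\alpha|\geq|\beta+\gamma|+1.
\end{equation}
These two inequalities imply $v(c_\alpha)+s|\alpha|\geq s|\beta+\gamma|+s$. It follows that $w_s$ is multiplicative, and that on the completion $D_s$ of $\Lambda[1/p]$ for $w_s$ we have
\begin{equation}\label{eq:gap}
w_s(XY-YX)\geq w_s(X)+w_s(Y)+s.
\end{equation}
The algebra $D(G_0,E)$ is the intersection of the $D_s$, and $p^\nu X_i=\log(1+b_i)$ in it \cite[\S4]{ST}. Moreover $(\Pi^{\la})'=D(G_0,E)\otimes_\Lambda M$ by \cite[Thm.~7.1]{ST}.

\subsection{Valuations on $M$}

Choose a presentation $M=\Lambda^r/N$, and let $m_1,\dots,m_r$ be the images of the standard basis vectors $\varepsilon_1,\dots,\varepsilon_r$. We call $\mu=b^\alpha\varepsilon_i$ a monomial of weight $|\mu|=|\alpha|$, and we extend $w_s$ to $\Lambda^r$ accordingly. A bar denotes reduction modulo $\varpi$. We filter $\overline\Lambda$ and $\overline\Lambda{}^r$ by weight and give $\overline M$ the quotient filtration. By \eqref{eq:structure}, $\gr\overline\Lambda$ is the commutative polynomial ring $\F[b_1,\dots,b_d]$.

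Choose a set $\mathcal B$ of monomials whose images form an $\F$-basis of $\gr\overline M$, and let $\cF\subset\Lambda^r$ be its closed $\cO$-span. The map $\overline\cF\to\overline M$ is bijective, since it is so on the graded pieces. As $M$ is $\cO$-flat and complete, $\cF\to M$ is bijective too. Hence $\Lambda^r=\cF\oplus N$. Let $P:\Lambda^r\to\cF$ be the projection, and transport $w_s$ from $\cF$ to $M$. The following lemma is a variant of a torsion-freeness result of \cite{Sor}.

\begin{lemma}\label{lem:basis}
There is $s_0\in(0,1]$ such that $w_s(Px)\geq w_s(x)$ for all $x\in\Lambda^r$ and all $s\le s_0$.
\end{lemma}

\begin{proof}
Choose $n_1,\dots,n_t\in N$ such that the principal symbols of the $\overline n_i$ generate $\gr\overline N$, and let $d_i$ be the weights of these symbols. Choose $s_0$ with $s_0d_i<v(\varpi)$ for all $i$. Then $w_{s_0}(n_i)=s_0d_i$, and the terms of $n_i$ which attain this value are those that appear in the symbol of $\overline n_i$.

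In $\gr\overline\Lambda{}^r$, a monomial $\mu$ is the sum of a combination of elements of $\mathcal B$ of weight $|\mu|$ and of a homogeneous combination of the symbols of the $\overline n_i$. Lift this identity to $\Lambda^r$ and use \eqref{eq:structure}. We find that any nonzero $x\in\Lambda^r$ can be written as $x=y+n+x'$ with $y\in\cF$, $n\in N$ and
\[
w_{s_0}(y)\geq w_{s_0}(x),\qquad w_{s_0}(n)\geq w_{s_0}(x),\qquad w_{s_0}(x')>w_{s_0}(x).
\]
On $\Lambda^r$ the function $w_{s_0}$ takes only finitely many values below any bound. So we can iterate, and we obtain the assertion for $s=s_0$.

Now write $P\mu=\sum_{\mu'\in\mathcal B}c_{\mu'}\mu'$. We know that $v(c_{\mu'})\geq0$ and $v(c_{\mu'})\geq s_0(|\mu|-|\mu'|)$. Therefore $v(c_{\mu'})\geq s(|\mu|-|\mu'|)$ for all $s\le s_0$, as required.
\end{proof}

From now on $s\le s_0$. By Lemma \ref{lem:basis}, the completion $M_s$ of $M[1/p]$ for $w_s$ is a $D_s$-module, with $w_s(Xm)\geq w_s(X)+w_s(m)$. It receives a $D(G_0,E)$-linear map from $(\Pi^{\la})'$, so both sides of \eqref{eq:casimir} agree on the elements of $M\subset M_s$.

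Fix $\fp$, an integer $0\le k<e$ and an embedding $\iota$ of the residue field of $L'$ into $\F$. Let $b_{kl}$ be the variable attached to $X_{kl}$, and put
\[
Y=Y_{k,\iota}=\sum_{l}[\iota(\overline\theta_l)]\,b_{kl}\in\Lambda,
\]
where $[\,\cdot\,]$ is the Teichm\"uller lift. Then $w_s(Y)=s\omega(k)$. For $m\in M_s$ define
\[
w_s^Y(m)=\lim_{n\to\infty}\bigl(w_s(Y^nm)-ns\omega(k)\bigr)\in\R\cup\{\infty\}.
\]
The sequence is non-decreasing. The function $w_s^Y$ satisfies the ultrametric inequality, and $w_s^Y(Ym)=w_s(Y)+w_s^Y(m)$.

\begin{lemma}\label{lem:local}
(i) For $X\in D_s$ and $m\in M_s$ we have $w_s^Y(Xm)\geq w_s(X)+w_s^Y(m)$.

(ii) Equality holds in (i) if $w_s(X-cY^n)>w_s(X)$ for some $c\in E$ and $n\geq0$.

(iii) For $X\in D(G_0,E)$ and $m\in M$, the function $s\mapsto w_s^Y(Xm)$ is concave on $(0,s_0]$.

(iv) If the symbol of $\overline Y$ is not nilpotent on $\gr\overline M$, then there is an $i$ such that $w_s^Y(m_i)=0$ for all $s$.
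\end{lemma}

\begin{proof}
(i) We have $Y^nX=\sum_i\binom ni(\ad Y)^i(X)\,Y^{n-i}$. By \eqref{eq:gap},
\[
w_s(Y^nXm)-ns\omega(k)\geq w_s(X)+\min_{0\le i\le n}\Bigl(is+w_s(Y^{n-i}m)-(n-i)s\omega(k)\Bigr).
\]
The $i$-th term of the minimum is always at least $is+w_s(m)$, and for fixed $i$ it tends to $is+w_s^Y(m)$ as $n\to\infty$. This gives (i).

(ii) Equality holds for $cY^n$, and (i) applies to $X-cY^n$.

(iii) The element $Y^nXm$ has an expansion $\sum_{\mu\in\mathcal B}c_\mu\mu$ which does not depend on $s$. So $w_s(Y^nXm)=\inf_\mu(v(c_\mu)+s|\mu|)$ is concave in $s$, and concavity passes to the limit.

(iv) The module $\gr\overline M$ is generated by the images of the $\varepsilon_i$. One of these is not killed by any power of the symbol of $\overline Y$. For this $i$ and every $n$, the expansion of $Y^nm_i$ has a unit coefficient at a monomial of weight $n\omega(k)$. Hence $w_s(Y^nm_i)\le ns\omega(k)$. The opposite inequality follows from Lemma \ref{lem:basis}.
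\end{proof}

\subsection{Symbols of root vectors}

The function $\psi(z)=z-\log_pz$ on $\R_{>0}$ has a unique minimum, at a point $z_0$. Put
\[
\rho(s)=\log_p(2ps)+\psi(z_0).
\]
Note that $\rho(s)\to-\infty$ as $s\to0$.

\begin{lemma}\label{lem:symbol}
(i) We have $w_s(p^\nu h)\geq\rho(s)+\log_p(W/2p)$ for all $s$.

(ii) Let $\sigma:L'\to E$ be an embedding, and let $N$ be an integer such that $\sigma$ induces $\iota^{p^N}$ on residue fields and $s(N):=z_0/(p^N\omega(k))<s_0$. Then $w_{s(N)}(p^\nu x_\sigma)=\rho(s(N))$, and there is $c\in E^\times$ such that
\[
w_s\bigl(p^\nu x_\sigma-cY^{p^N}\bigr)>w_s(p^\nu x_\sigma)
\]
for all $s$ in a neighbourhood of $s(N)$. Here $N\geq0$ is understood.
\end{lemma}

\begin{proof}
If $b_i$ has weight $\omega_i$, then
\[
w_s(b_i^n/n)=ns\omega_i-v(n)=\log_p(s\omega_i)+\psi(ns\omega_i)+\bigl(\log_pn-v(n)\bigr).
\]
This is at least $\log_p(s\omega_i)+\psi(z_0)$, with equality exactly when $n$ is a power of $p$ and $ns\omega_i=z_0$. Taking $\omega_i=W$ gives (i).

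For (ii), we have $p^\nu x_\sigma=\sum_{k',l}\sigma(\varpi'^{k'}\theta_l)\log(1+b_{k'l})$, and
\[
v\bigl(\sigma(\varpi'^{k'}\theta_l)\bigr)+\log_p(s\omega(k'))=\log_p(2ps).
\]
So every term of $p^\nu x_\sigma$ has valuation at least $\rho(s)$. At $s=s(N)$, equality holds for the term in $b_{k'l}^n$ exactly when $n$ is a power of $p$ and $n\omega(k')=p^N\omega(k)$. Since $|k-k'|<e$, this means that $k'=k$ and $n=p^N$. The sum of these terms is
\[
c\sum_l\sigma(\theta_l)\,b_{kl}^{p^N},\qquad c=\pm p^{-N}\sigma(\varpi')^k.
\]
By \eqref{eq:gap} and the assumption on $\sigma$, it agrees with $cY^{p^N}$ up to terms of larger valuation. The strict inequality persists near $s(N)$, because both sides are continuous in $s$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:torus}}\label{ss:proof-torus}

We claim that for all $\fp$, $k$ and $\iota$, the symbol of $\overline Y_{k,\iota}$ is nilpotent on $\gr\overline M$. Assume not. Put $Y=Y_{k,\iota}$, and let $m=m_i$ be given by Lemma \ref{lem:local}(iv).

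Choose large integers $N'\le N<N'+f$ such that $\tau$ induces $\iota^{p^N}$ and $\tau'$ induces $\iota^{p^{N'}}$. Put $s_1=s(N)$ and $s_2=s(N')$. Then $s_1\le s_2$ and $\rho(s_2)\le\rho(s_1)+f$. Consider the concave function
\[
\varphi(s)=w_s^Y(p^\nu x_{\tau'}m).
\]
By Lemmas \ref{lem:local}(ii) and \ref{lem:symbol}(ii), $\varphi(s_2)=\rho(s_2)$, and near $s_2$ the function $\varphi$ is affine with positive slope $p^{N'}\omega(k)$. Concavity therefore gives $\varphi(s_1)\le\varphi(s_2)$. Applying the same two lemmas to $x_\tau$ at $s_1$, we get
\begin{equation}\label{eq:upper}
w_{s_1}^Y(p^{2\nu}x_\tau x_{\tau'}m)=\rho(s_1)+\varphi(s_1)\le2\rho(s_1)+f.
\end{equation}

On the other hand, $w_s(p^{2\nu}c_2h^2)>2\rho(s)+f$ by Lemma \ref{lem:symbol}(i) and \eqref{eq:W}. The same inequality holds for $p^{2\nu}c_1h$ and $p^{2\nu}c_0$ when $s$ is small, because $\rho(s)\to-\infty$. So for large $N$, Lemma \ref{lem:local}(i) gives
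\[
w_{s_1}^Y\bigl(p^{2\nu}(c_2h^2+c_1h+c_0)m\bigr)>2\rho(s_1)+f.
\]
This contradicts \eqref{eq:casimir} and \eqref{eq:upper}, and the claim follows.

The matrix $(\iota(\overline\theta_l))_{\iota,l}$ is invertible, so all the variables $b_{kl}$ are nilpotent on $\gr\overline M$. Hence $\gr\overline M$ is finitely generated over the polynomial ring in the remaining variables, which come from $T_0$. Lifting generators, we see that $\overline M$ is finitely generated over $\F[\![T_0]\!]$. By Nakayama's lemma, $M$ is finitely generated over $\cO[\![T_0]\!]$. \qed

\medskip

We will use the theorem in the following form.

\begin{corollary}\label{cor:weaker}
Let $V\subset\Pi$ be a $T$-stable subspace. Let $\|\cdot\|$ be a $T$-invariant norm on $V$ with values in $|E|$, which is bounded above by the norm of $\Pi$, and let $\cL$ be its unit ball. Then $(\cL/\varpi\cL)^{T_0}$ is a finite set.
\end{corollary}

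\begin{proof}
The closure of $V$ in $\Pi$ is admissible over $T_0$, so the dual $M'$ of its unit ball is finitely generated over the noetherian ring $\cO[\![T_0]\!]$. An element of $\Hom_\cO(\cL,\cO)$ is bounded by $1$ on $V\cap\Pi^\circ$. Thus $\Hom_\cO(\cL,\cO)$ is a closed submodule of $M'$, and is finitely generated. The completion of $V$ for $\|\cdot\|$ has an orthonormal basis, so $\Hom_\cO(\cL,\cO)$ surjects onto the dual of $\cL/\varpi\cL$. The $T_0$-coinvariants of this dual are therefore finite.
\end{proof}

\begin{remark}
Theorem \ref{thm:torus} is false for the maximal compact subgroup of a split torus. Indeed, this group has infinitely many open orbits on $\mathbb P^1(L)$, so it has infinite dimensional invariants in $C^\infty(\mathbb P^1(L),\F)$. This is why split primes are excluded from $\Sigma$.
\end{remark}

\section{Automorphic forms and CM points}\label{sec:forms}

We return to the global setting and assume that $\pi$ does not have complex multiplication. Let $\Q_\pi$ be its Hecke field, with ring of integers $\Z_\pi$. Let $S$ be the set of primes of $F$ dividing $p\fl\fc$, the conductor of $\pi$ or the discriminant of $K/F$. We assume that $E$ contains $\Q_\pi$ and all conjugates of $K$.

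\subsection{Toric periods}\label{ss:periods}

Let $\chi$ be a ring class character. By the theorem of Tunnell \cite{Tun} and Saito \cite{Sai}, for each place $w$ there is a unique quaternion algebra $\B_w\supset K_w$ such that $\pi_w$ transfers to a representation $\pi_w^\B$ of $\B_w^\times$ with $\Hom_{K_w^\times}(\pi_w^\B,\chi_w)\neq0$. The algebra $\B_w$ is ramified if $w$ is infinite, and split if $\pi_w$ is unramified. The sign $\epsilon(\pi,\chi)$ is $+1$ or $-1$ according as the number of ramified places is even or odd. We speak of the \emph{even case} and the \emph{odd case}.

Only finitely many collections $\B=(\B_w)$ occur. Moreover $\B_\fl$ is split when $\chi_\fl$ is sufficiently ramified, since $\pi_\fl^\B$ is finite dimensional otherwise. For the rest of this section we fix $\B$, split at $\fl$. Put
\[
G_f=\B_f^\times/\A_f^\times,\qquad G_w=\B_w^\times/F_w^\times,\qquad G=\prod_{\fp\in\Sigma}G_\fp,\qquad T=\prod_{\fp\in\Sigma}\bT(F_\fp).
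\]
Let $G_\fl^1$ be the image of $\SL_2(\Q_\ell)$ in $G_\fl\cong\PGL_2(\Q_\ell)$. For $w\notin S$ we fix a maximal compact subgroup $U_w\cong\PGL_2(\cO_{F_w})$ containing $T^c_w$. The representation $\pi_f^\B$ of $G_f$ has the following model $V$ over $\Q_\pi$.

In the even case $\B$ comes from a totally definite quaternion algebra $B\supset K$. We let $V$ be the space of $\Q_\pi$-valued functions on $B^\times\backslash G_f$ which belong to the transfer of $\pi$.

In the odd case $\B$ defines a tower of Shimura curves over $F$. We let $X_U$, for $U\subset G_f$ compact open, be their (compactified) quotients by the centre, with Jacobians $J_U$. By \cite[\S3.2]{YZZ} there is a simple abelian variety $A/F$ with $\End(A)=\Z_\pi$ such that $V=\varinjlim_U\Hom(J_U,A)\otimes\Q$ is a model of $\pi_f^\B$. As in \emph{loc.~cit.}, we use the Hodge class to view an element of $V$ as a map from $X_U$ to $A\otimes\Q$. Each $g\in\bT(F)\backslash G_f$ defines a CM point $x_g\in X_U(K^{\rm ab})$, and $\Gal(K^{\rm ab}/K)$ acts on these points through left translation by $\bT(\A_f)$. For $f\in V$ we put $f(g)=f(x_g)\in A(K^{\rm ab})\otimes\Q$.

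In both cases an element of $V$ gives a function on $\bT(F)\backslash G_f$, and $G_f$ acts by right translation. For $f\in V\otimes_{\Q_\pi}\overline\Q$ put
\[
P_\chi(f)=\int_{\bT(F)\backslash\bT(\A_f)}\chi(t)^{-1}f(t)\,dt.
\]
This is a finite sum, and we extend it linearly to $V\otimes_{\Q_\pi}\overline\Q_p$. The formulas of Waldspurger \cite{Wal} and of Yuan--Zhang--Zhang \cite[Thm.~1.2]{YZZ}, together with the positivity of the N\'eron--Tate height, give the following.

\begin{theorem}\label{thm:WYZZ}
Assume that $P_\chi$ is not identically zero. Then $L(1/2,\pi\times\chi)\neq0$ in the even case, and $L'(1/2,\pi\times\chi)\neq0$ in the odd case.
\end{theorem}

\subsection{Infinitesimal characters}\label{ss:inf}

Fix a unipotent element $u\in G_\fl^1$ and a root of unity $\zeta\in\cO$ of $\ell$-power order, with $\zeta\neq1$. Fix a compact open subgroup $U^\Sigma=\prod_{w\notin\Sigma}U_w$ such that $u$ normalizes $U_\fl$. Put
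\[
V'=\{f\in(V\otimes_{\Q_\pi}E)^{U^\Sigma}:\ uf=\zeta f\}.
\]
We call $f\in V'$ \emph{integral} if it takes values in $\cO$ (even case), or if it lies in $\Hom(J_U,A)\otimes_{\Z_\pi}\cO$ for some $U$ containing $U_w$ for all $w\notin S$ (odd case).

\begin{proposition}\label{prop:banach}
There are an admissible unitary Banach representation $\Pi$ of $G$ with an infinitesimal character, and a $G$-equivariant map $V'\to\Pi$, such that every $f\in V'$ whose image lies in the unit ball is integral.
\end{proposition}

\begin{proof}
Let $G_p=\prod_{\fp\mid p}G_\fp$, and let $U_p\subset G_p$ be a small pro-$p$ open subgroup. Let $i=0$ in the even case and $i=1$ in the odd case. Let $\widetilde H$ be the $\zeta$-eigenspace of $u$ in the completed cohomology of degree $i$ and tame level $\prod_{w\nmid p}U_w$, with coefficients in $\cO$; for modular curves we use the open curves. As $u$ acts through a finite $\ell$-group, $\widetilde H$ is a direct summand.

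The dual of $\widetilde H$ is finite free over $\cO[\![U_p]\!]$. This is clear for $i=0$. For $i=1$, note that $u$ acts trivially on $H^0$ and $H^2$ of the curves, because $\Nrd(u)=1$. So the $\zeta$-part of the perfect complex which computes completed homology has, modulo the maximal ideal of $\cO[\![U_p]\!]$, homology only in degree one. This gives the freeness.

Let $R$ be the localization, at the maximal ideal given by $\pi$, of the completed Hecke algebra outside $S$ acting on $\widetilde H$. It is a complete local noetherian ring carrying a two-dimensional determinant of $\Gal(\overline F/F)$. Let $R^{\rm rig}$ be the ring of functions on its rigid generic fibre. By \cite[Thm.~1.1]{PQ}, there is a homomorphism from the centre of the enveloping algebra of $\Lie(G_p)\otimes E$ to $R^{\rm rig}$, whose value at each point is given by the Hodge--Tate--Sen weights of the corresponding Galois representation.

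Let $\mathcal W$ be an irreducible algebraic representation of $G_p$. The space $\Hom_{U_p}(\mathcal W,\widetilde H[1/p])$ consists of classical forms of weight $\mathcal W$, so the Hecke algebra acts on it semisimply. At each eigensystem occurring in it, the above homomorphism specializes to the infinitesimal character of $\mathcal W$, because the Galois representations have the expected Hodge--Tate weights \cite{Ski}. By \cite[Thm.~1.1]{DPS}, these two facts and the freeness imply that every eigenspace of $R$ in $\widetilde H[1/p]$ has an infinitesimal character. Let $\Pi_0$ be the subspace of the eigenspace of $\pi$ which is fixed by $U_\fp$ for all $\fp\mid p$ outside $\Sigma$. It is an admissible unitary representation of $G$ with an infinitesimal character.

In the even case we take $\Pi=\Pi_0$. In the odd case, let
\[
\cT=T_pA\otimes_{\Z_\pi\otimes\Z_p}\cO,
\]
which is free of rank two over $\cO$, and take $\Pi=\Pi_0\otimes_\cO\cT$. We map $f$ to the homomorphism that it induces on Tate modules, viewed in $H^1(X_U,E)\otimes_\cO\cT$. If the image of $f$ lies in the unit ball, then this class is integral after shrinking $U$ at $p$. Since the cokernel of $\Hom(J_U,A)\otimes\Z_p\to\Hom(T_pJ_U,T_pA)$ is torsion-free, $f$ is integral.
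\end{proof}

\subsection{Kummer theory}\label{ss:kummer}

In this subsection we are in the odd case. Let $H$ be the union of the ring class fields of $K$ unramified outside $S$, and let $c\in\Gal(\overline F/F)$ be a complex conjugation. It acts on $\Gal(H/K)$ by inversion. Put
\[
\cS=\{\sigma\in\Gal(\overline F/F):\ \sigma=c\text{ on }K(A[p^\infty])\}.
\]
If $\sigma\in\cS$, then $\sigma^2$ lies in $\Gamma:=\Gal(\overline F/H(A[p^\infty]))$. For $y\in A(H)$ let $\kappa_y:\Gamma\to T_pA$ be the Kummer homomorphism. We obtain $\cO$-linear maps
\[
\lambda_\sigma:A(H)\otimes_{\Z_\pi}\cO\to\cT,\qquad\lambda_\sigma(y)=\kappa_y(\sigma^2).
\]
Since $\pi$ does not have complex multiplication, each open subgroup of $\Gal(\overline F/F)$ acts absolutely irreducibly on $\cT[1/p]$. The same holds for every other embedding of $\Q_\pi$ into $\overline\Q_p$.

\begin{lemma}\label{lem:detect}
If $y\in A(H)\otimes_{\Z_\pi}E$ is nonzero, then $\lambda_\sigma(y)\neq0$ for some $\sigma\in\cS$.
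\end{lemma}

\begin{proof}
Let $H'\subset H$ be a finite Galois extension of $F$ which contains $K$ and over which $y$ is defined. The class of $y$ in $H^1(H',\cT[1/p])$ is nonzero. By Bogomolov's theorem \cite{Bog}, the group $\Gal(H(A[p^\infty])/H')$ contains an element acting on $T_pA$ as a nontrivial homothety. This element is central, since $H/H'$ is abelian. So the group has no cohomology in $\cT[1/p]$, and $\kappa_y\neq0$. Likewise $\kappa_{cy}\neq0$.

For $\gamma\in\Gamma$ we have $c\gamma\in\cS$ and
\[
\lambda_{c\gamma}(y)=\kappa_y(c\gamma c^{-1})+\kappa_y(\gamma)=c\,\kappa_{cy}(\gamma)+\kappa_y(\gamma).
\]
Assume that this vanishes for all $\gamma$. Both $\kappa_y$ and $\kappa_{cy}$ are equivariant for $\Gal(\overline F/H')$, and by irreducibility the image of $\kappa_{cy}$ spans $\cT[1/p]$. Hence $c$ commutes with $\Gal(\overline F/H')$ on $\cT[1/p]$, and is a scalar. This is absurd, as its eigenvalues are $1$ and $-1$.
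\end{proof}

\begin{lemma}\label{lem:finite}
Let $\Omega_n$ be the extension of $H$ generated by all points $z\in A(\overline F)$ with $p^nz\in A(H)$. Then $\Omega_n\cap K(A[p^\infty])$ is finite over $K$.
\end{lemma}

\begin{proof}
Let $\mathcal H=\Gal(K(A[p^\infty])/K)$, and let $\mathcal H'$ be the quotient corresponding to the intersection. Both are compact $p$-adic Lie groups. The group $\Gal(\Omega_n/H)$ has finite exponent, so its image in $\mathcal H'$ is finite. Therefore $\Lie\mathcal H'$ is an abelian quotient of $\Lie\mathcal H$ on which $c$ acts by $-1$. By the irreducibility recalled above, $\Lie\mathcal H$ is reductive and its centre is contained in $\Q_\pi\otimes\Q_p$, on which $c$ acts trivially. Hence $\Lie\mathcal H'=0$.
\end{proof}

\subsection{Reductions of toric eigenvectors}\label{ss:norm}

We now treat the two cases together. Let $\cE$ be the following set of linear forms on the space in which our functions take their values. In the even case $\cE$ consists of the identity. In the odd case it consists of the two coordinates of $\lambda_\sigma$, in a fixed basis of $\cT$, for all $\sigma\in\cS$.

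Fix a coset $g_*G_\fl^1\subset G_\fl$ and put $\cC=\bT(\A_f)\,g_*G_\fl^1\subset G_f$. This set is stable under right translation by $T$ and by $u$. In the odd case the points $x_g$, $g\in\cC$, are defined over $H$ as long as $U$ contains $U_w$ for $w\notin S$. For $f\in V'$ define
\[
\|f\|=\sup\{|\lambda(f(g))|:\ \lambda\in\cE,\ g\in\cC\}.
\]

\begin{lemma}\label{lem:norm}
The function $\|\cdot\|$ is a $T$-invariant norm on $V'$, bounded above by the norm of $\Pi$.
\end{lemma}

\begin{proof}
The invariance is clear. For the bound, by Proposition \ref{prop:banach} it suffices to show that $\|f\|\le1$ if $f$ is integral. This is obvious in the even case. In the odd case, $x_g$ and $x_{gu}$ lie on the same geometric component of $X_U$, and
\begin{equation}\label{eq:difference}
f(g)=(\zeta-1)^{-1}f\bigl([x_{gu}]-[x_g]\bigr).
\end{equation}
As $\ell\neq p$, the element $\zeta-1$ is a unit of $\cO$. So $f(g)$ lies in the image of $A(H)\otimes\cO$.

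Assume now that $f\neq0$ and $\|f\|=0$. Then $f$ vanishes on $\cC$; in the odd case this uses Lemma \ref{lem:detect}. Put $\epsilon_*=\eta(\Nrd g_*)$. By class field theory, the kernel of $\eta$ on $\A_f^\times$ is generated by the norms from $K$ and the totally positive elements of $F^\times$.

In the even case, strong approximation then shows that $\cC$ is dense in the part of $B^\times\backslash G_f$ where $\eta\circ\Nrd=\epsilon_*$. So $f$ vanishes on this part.

In the odd case, take $U$ small enough that $\eta\circ\Nrd$ is a function on the geometric components of $X_U$. Each component where it equals $\epsilon_*$ contains infinitely many points $x_g$ with $g\in\cC$. Write $f=\sum a_if_i$, where the $f_i:X_U\to A$ are morphisms and the $a_i\in E$ are linearly independent over $\Q_\pi$. The $f_i$ map these points into the torsion subgroup of $A(K^{\rm ab})$. This group is finite, because $A$ has no factor with complex multiplication \cite{Zar}. So the $f_i$ are constant on these components, and $f$ vanishes on their Jacobians.

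In both cases $(\eta\circ\Nrd)\cdot f=-\epsilon_*f$. Hence $\pi\cong\pi\otimes\eta$, contrary to our assumption.
\end{proof}

The same formula defines $\|\cdot\|$ on $V'\otimes_EE'$ for any finite extension $E'/E$. The following proposition is the source of the uniformity in Theorem \ref{thm:main}.

\begin{proposition}\label{prop:finite}
There is a finite set $\Phi\subset V'$ of vectors of norm one with the following property. Let $E'/E$ be any finite totally ramified extension, and let $f\in V'\otimes_EE'$ be a nonzero eigenvector for $T$. Then, after multiplying $f$ by a scalar, we have $\|f-f_0\|<1$ for some $f_0\in\Phi$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:norm}, $V'$ embeds in $\Pi$ and Corollary \ref{cor:weaker} applies. Let $\Phi$ be a set of lifts of the nonzero elements of $(\cL/\varpi\cL)^{T_0}$.

Let $\varpi_{E'}$ be a uniformizer of $E'$, and write $f=\sum_{0\le i<[E':E]}\varpi_{E'}^if_i$ with $f_i\in V'$. Then $\|f\|=\max_i|\varpi_{E'}|^i\|f_i\|$. Scale $f$ so that $\|f\|=1$. As the norms $\|f_i\|$ lie in $|E|$, we get $\|f_0\|=1$ and $\|f-f_0\|<1$. The pro-$p$ group $T_0$ acts on $f$ by roots of unity of $p$-power order, so $\|tf_0-f_0\|<1$ for $t\in T_0$. Thus $f_0$ is congruent modulo $\varpi\cL$ to an element of $\Phi$.
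\end{proof}

\subsection{Results of Cornut and Vatsal}

By a \emph{reduction map} we mean one of the following maps $\Red$ from $G_f$ to a finite set, where $U\subset G_f$ is a compact open subgroup. In the even case, it is the projection to $B^\times\backslash G_f/U$. In the odd case, it sends $g$ to the reduction of $x_g\in X_U$ at a fixed place of $\overline F$ above $\fq$, where $\fq\notin S$ is inert in $K$, $U$ is maximal at $\fq$, and $X_U$ has good reduction at $\fq$. These reductions are supersingular points, and they are described in \cite[\S3]{CV05} by double cosets of a definite quaternion algebra. The following is a special case of \cite[Cor.~2.10]{CV05}, which rests on Ratner's theorem.

\begin{theorem}\label{thm:CV}
Let $\Red$ be a reduction map. Let $\delta_1,\dots,\delta_r\in\bT(\A_f)$ be pairwise distinct modulo $\bT(F)\bT(\A_f^{\fl})$, where $\A_f^\fl$ denotes the finite ad\`eles outside $\fl$. Let $t_1\in\bT(\A_f)$, and let $(g_a)$ be a sequence in $G_\fl$ which tends to infinity in $\bT(F_\fl)\backslash G_\fl$. Then for all large $a$ and all $h_1,\dots,h_r\in G_\fl^1$, there is $t\in\bT(\A_f)$ such that
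\[
\Red(\delta_itg_a)=\Red(\delta_it_1g_ah_i)\qquad(1\le i\le r).
\]
\end{theorem}

\begin{proposition}\label{prop:specialize}
Let $f_0\in V'$ with $\|f_0\|=1$. There are $\lambda\in\cE$ and a reduction map $\Red$ such that the function
\[
\phi:\cC\to\F,\qquad\phi(g)=\lambda(f_0(g))\bmod\varpi,
\]
is nonzero and $\phi(g)$ depends only on $\Red(g)$.
\end{proposition}

\begin{proof}
There is nothing to prove in the even case. In the odd case, choose $n\geq1$ and a level $U$ normalized by $u$ such that $p^{n-1}f_0=\sum a_if_i$, with $a_i\in\cO$ and $f_i\in\Hom(J_U,A)$. Choose $g_0\in\cC$ and $\sigma_0\in\cS$ with $\lambda_{\sigma_0}(f_0(g_0))\notin\varpi\cT$. Put $y_i(g)=f_i([x_{gu}]-[x_g])\in A(H)$. By \eqref{eq:difference}, for $\sigma\in\cS$ the class of $\lambda_\sigma(f_0(g))$ modulo $\varpi$ is determined by the points
\begin{equation}\label{eq:kummer}
(\sigma^2-1)\bigl(p^{-n}y_i(g)\bigr)\in A[p^n].
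\end{equation}

By Lemma \ref{lem:finite}, there is a finite Galois extension $H'/F$ which contains $\Omega_n\cap K(A[p^\infty])$ and over which the points $p^{-n}y_i(g_0)$ are defined. By Chebotarev's theorem there is a prime $\fq\notin S$ of good reduction for $X_U$, and a place above it with a Frobenius element $\mathrm{Fr}$, such that $\mathrm{Fr}=\sigma_0$ on $H'$. In particular $\fq$ is inert in $K$. Since $\mathrm{Fr}=c$ on $\Omega_n\cap K(A[p^\infty])$, there is $\sigma\in\cS$ with $\sigma=\mathrm{Fr}$ on $\Omega_n$.

For $g=g_0$, the points \eqref{eq:kummer} are the same for $\sigma$ and for $\sigma_0$. So $\lambda_\sigma(f_0(g_0))\notin\varpi\cT$. Reduction at the chosen place is injective on $A[p^n]$ and commutes with Frobenius. Hence for any $g$ the points \eqref{eq:kummer} depend only on the reductions of the $y_i(g)$, and thus only on the reduction of $x_g$. We take for $\lambda$ a suitable coordinate of $\lambda_\sigma$.
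\end{proof}

\section{Non-vanishing of twisted $L$-values}\label{sec:nonvanishing}

In this section $\chi$ runs over the ring class characters of conductor $\fc'\fl^k\prod_{\fp\in\Sigma}\fp^{n_\fp}$ with $\fc'\mid\fc$. We write $\overline\chi$ for the reduction of $\chi$, with values in $\overline\F_p^\times$. The words ``for large $k$'' always refer to a bound which is independent of the $n_\fp$.

\subsection{Preparations}\label{ss:prep}

Consider the profinite group
\[
\cG=\bT(F)\backslash\bT(\A_f)\Big/\prod_{w\neq\fl}T_w^c.
\]
The map $T_\fl^c\to\cG$ has finite kernel and cokernel. Since $F_\fl=\Q_\ell$, the torsion subgroup $\Delta$ of $\cG$ is finite and $\cG/\Delta\cong\Z_\ell$. Let $\delta_1=1,\delta_2,\dots,\delta_r\in\bT(\A_f)$ be representatives of $\Delta$.

\begin{lemma}\label{lem:distinct}
The $\delta_i$ are pairwise distinct modulo $\bT(F)\bT(\A_f^\fl)$.
\end{lemma}

\begin{proof}
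Let $\delta\in\bT(\A_f^\fl)$ have image in $\Delta$. Then $\delta^n=\gamma t$ for some $n\geq1$, $\gamma\in\bT(F)$ and $t\in\prod_{w\neq\fl}T^c_w$. The component at $\fl$ shows that $\gamma=1$. The groups $\bT(F_w)/T_w^c$ are torsion-free, so $\delta\in\prod_{w\neq\fl}T_w^c$, and its image in $\cG$ is trivial.
\end{proof}

There is an integer $n_0$ such that, for all $\chi$, the character $\chi^{n_0}$ is trivial on $T_w^c$ for $w\notin\Sigma\cup\{\fl\}$ and has $p$-power order on $T$. We choose $E$ as in \S\ref{sec:forms}, containing the roots of unity of order $4\ell n_0r$, and such that $E(\mu_{p^\infty})/E$ is totally ramified. This has the following consequences.
\begin{itemize}
\item The values of $\chi$ on $\prod_{w\neq\fl}T_w^c$ generate a totally ramified extension $E_\chi$ of $E$.
\item The values of $\overline\chi$ on $\prod_{w\neq\fl}T_w^c$ and on the $\delta_i$ lie in $\F$. As $\cG/\Delta$ is a pro-$\ell$ group, all values of $\overline\chi$ lie in $\F^\times\mu_{\ell^\infty}$.
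\item If $\xi\in\F^\times\mu_{\ell^\infty}$ does not lie in $\F$, then its trace to $\F$ is zero. Indeed $\F$ contains $\mu_\ell$, and $\mu_4$ if $\ell=2$, so the minimal polynomial of $\xi$ has the form $X^{\ell^j}-\xi^{\ell^j}$ with $j\geq1$.
\end{itemize}
Let $\ell^\beta$ be the order of $\mu_{\ell^\infty}(\F)$.

Choose a small nonzero $Z\in\Lie\bT(F_\fl)$, so that $z(x)=\exp(xZ)$ defines an embedding of $\Z_\ell$ into $\bT(F_\fl)$ and into $\cG$. Define $a=a(\chi)$ by the condition that $\chi(z(1))$ has order $\ell^{a+\beta}$. Then $a\to\infty$ as $k\to\infty$, and we assume $a\geq1$. Put $\zeta=\chi(z(\ell^a))\in\cO$, a root of unity of order $\ell^\beta$. The open subgroups of $\cG/\Delta\cong\Z_\ell$ are totally ordered and $\overline\chi(z(1))\notin\F$, so
\begin{equation}\label{eq:kernel}
\{t\in\cG:\ \overline\chi(t)\in\F\}=\Delta\times z(\ell^a\Z_\ell).
\end{equation}
(The condition on the left does not depend on the lift of $t$ to $\bT(\A_f)$.)

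For large $k$ the algebra $\B$ attached to $\chi$ is split at $\fl$. Identify $G_\fl$ with $\PGL_2(\Q_\ell)$ in such a way that the upper right entry $z_{12}$ of the trace zero matrix $Z$ is nonzero, and put
\[
g_a=\begin{pmatrix}\ell^a&0\\0&1\end{pmatrix},\qquad u=\begin{pmatrix}1&z_{12}\\0&1\end{pmatrix}.
\]
As $a\to\infty$, the matrix $\ell^ag_a^{-1}Zg_a$ tends to $u-1$. Hence $g_a$ tends to infinity in $\bT(F_\fl)\backslash G_\fl$, and
\begin{equation}\label{eq:limit}
g_a^{-1}z(\ell^a)g_a\longrightarrow u.
\end{equation}
The coset $g_aG_\fl^1$ depends only on the parity of $a$.

\subsection{Proof of Theorem \ref{thm:main}}

There are finitely many possibilities for the collection $\B$, for the restrictions $\chi|_{T_w^c}$ with $w\notin\Sigma\cup\{\fl\}$, for $\zeta$, and for the parity of $a$. It is enough to treat the characters for which all these data are fixed.

For $w\notin\Sigma\cup\{\fl\}$, the representation $\pi^\B_w$ contains a nonzero vector on which $T_w^c$ acts by $\chi$. If $w$ does not split in $K$ this follows from the definition of $\B_w$, and otherwise from the Kirillov model; for $w\notin S$ we take the spherical vector. By the Kirillov model again, $\pi_\fl$ contains a nonzero vector on which $u$ acts by $\zeta$. Choose $U^\Sigma$ as in \S\ref{ss:inf}, fixing all these vectors.

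We apply \S\ref{ss:norm} to the resulting space $V'$, with $\cC=\bT(\A_f)g_aG_\fl^1$. Let $\Phi$ be the finite set of Proposition \ref{prop:finite}. For each $f_0\in\Phi$ fix $\lambda$, $\Red$ and $\phi$ as in Proposition \ref{prop:specialize}, and an element $t_1\in\bT(\A_f)$ such that $\phi$ does not vanish identically on $t_1g_aG_\fl^1$. None of these choices depends on $\chi$. We take $k$ so large that
\begin{itemize}
\item $g_a^{-1}z(\ell^a)g_a\in uU_\fl$, which is possible by \eqref{eq:limit};
\item the conclusion of Theorem \ref{thm:CV} holds for $\delta_1,\dots,\delta_r$ and for each of the finitely many pairs $(\Red,t_1)$, which is possible by Lemma \ref{lem:distinct}.
\end{itemize}

By the definition of $\B_\fp$ for $\fp\in\Sigma$ and the compactness of $T$, there is a nonzero $f\in V'\otimes_EE_\chi$ on which $\prod_{w\neq\fl}T_w^c$ acts by $\chi$. By Proposition \ref{prop:finite} we may assume that $\|f-f_0\|<1$ with $f_0\in\Phi$. We will show that $P_\chi(g_af)\neq0$. By Theorem \ref{thm:WYZZ} this proves Theorem \ref{thm:main}.

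Assume that $P_\chi(g_af)=0$. We have
\[
f(t\,z(\ell^a)g_a)=f(tg_au)=\zeta f(tg_a)=\chi(z(\ell^a))f(tg_a).
\]
So the function $t\mapsto\chi(t)^{-1}f(tg_a)$ factors through the finite group $\cG/z(\ell^a\Z_\ell)$, and its sum over this group is zero. We apply $\lambda$ and reduce modulo the maximal ideal of $\overline\Z_p$. Since $\|f-f_0\|<1$, we obtain
\[
\sum_{t'\in\cG/z(\ell^a\Z_\ell)}\overline\chi(t')^{-1}\phi(t'g_a)=0.
\]
Let $t\in\bT(\A_f)$. Multiply this equation by $\overline\chi(t)$ and take the trace from $\F(\overline\chi)$ to $\F$. The function $\phi$ has values in $\F$, and $[\F(\overline\chi):\F]$ is a power of $\ell$, hence nonzero in $\F$. By \eqref{eq:kernel} only the terms with $t'\in t\Delta$ survive. Thus
\begin{equation}\label{eq:relation}
\sum_{i=1}^r\overline\chi(\delta_i)^{-1}\phi(\delta_itg_a)=0\qquad\text{for all }t\in\bT(\A_f).
\end{equation}

Since $\phi$ factors through $\Red$, Theorem \ref{thm:CV} and \eqref{eq:relation} give
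\[
\sum_{i=1}^r\overline\chi(\delta_i)^{-1}\phi(\delta_it_1g_ah_i)=0\qquad\text{for all }h_1,\dots,h_r\in G_\fl^1.
\]
Choose $h_1$ with $\phi(t_1g_ah_1)\neq0$. Replace $h_1$ by $h_1u$, keep the other $h_i$, and subtract. As $\phi(gu)=\overline\zeta\phi(g)$, we find that
\[
(\overline\zeta-1)\,\phi(t_1g_ah_1)=0.
\]
This is a contradiction, because $\overline\zeta\neq1$ in $\F$. \qed

\subsection{Mordell--Weil groups}

We use the following result of Nekov\'a\v{r}. Let $A/F$ be a modular elliptic curve without complex multiplication, attached to $\pi$, and let $\chi$ be a ring class character. If $L(s,\pi\times\chi)$ vanishes to order $0$ or $1$ at $s=1/2$, then this order is equal to the multiplicity of $\chi$ in $A(K^{\rm ab})\otimes\C$. See \cite{Nek12} for order $0$, and \cite{Nek07} together with \cite{YZZ} for order $1$.

\begin{proof}[Proof of Theorem \ref{thm:MW}]
Let $\chi$ be a character of $\Gal(H_\infty/K)$. By the assumptions on $\fn$, the algebra $\B_w$ is ramified exactly at the infinite places and at the inert primes which divide $\fn$ to an odd power. So $\epsilon(\pi,\chi)=\epsilon$. The character $\chi$ factors through $\Gal(H_k/K)$ unless $\fl^{k+1}$ divides its conductor. Assertion (ii) now follows from Theorem \ref{thm:main} and the result just recalled.

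If $\epsilon=+1$, the same argument shows that $\Gamma_k=\Gal(H_\infty/H_k)$ acts trivially on $A(H_\infty)\otimes\Q$ for large $k$. The torsion subgroup of $A(H_\infty)$ is finite by \cite{Zar}, say of exponent $n$, and we may assume that $\Gamma_k$ fixes it. For $y\in A(H_\infty)$, the map $\sigma\mapsto\sigma y-y$ is then a homomorphism from $\Gamma_k$ to this torsion subgroup. Hence the $n$-th powers in $\Gamma_k$ act trivially on $A(H_\infty)$. As $\Gamma_k$ is an abelian $\ell$-adic Lie group, they form an open subgroup, which contains $\Gamma_{k'}$ for all large $k'$. This proves (i).
\end{proof}

\end{document}
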